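\documentclass[letterpaper, DIV=13]{scrartcl}

\usepackage{amssymb, amsthm, mathtools, bbm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cQ}{\mathcal{Q}_N}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\title{\raggedright Mobility Edge and Fractal Eigenvectors of the Quantum Random Energy Model}
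\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We study the eigenvectors of the Quantum Random Energy Model at every non-zero energy density and every strength of the transversal field. Manai and Warzel described them at the very bottom of the spectrum. We prove that, outside narrow paramagnetic bands, there is a sharp mobility edge, given by an explicit equation. Below it, every eigenvector is localized on a bounded number of configurations. Above it, typical eigenvectors are delocalized but not ergodic, and we compute their fractal dimension exactly. The edge is the one predicted by Faoro, Feigel'man and Ioffe. The dimension agrees with their prediction near the edge and is strictly larger near the center of the spectrum. We also obtain the bound $\|\psi\|_\infty^2\le 2^{-N+o(N)}$ conjectured for the paramagnetic ground state.

\tableofcontents

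\section{Introduction and main results}

\subsection{Quantum random energy model}

Let $\cQ=\{-1,1\}^N$ be the Hamming cube with distance $d(x,y)$, balls $B_r(x)$ and spheres $S_r(x)$. The Quantum Random Energy Model (QREM) \cite{Der80,Gold90} is the random matrix
\[
H=\Gamma T+U,\qquad (T\psi)(x)=-\sum_{y\in S_1(x)}\psi(y),
\]
on $\ell^2(\cQ)$. Here $\Gamma>0$, and $U$ is diagonal with independent centered Gaussian entries of variance $N$. The minimum of $U$ is close to $-\beta_cN$, where $\beta_c=\sqrt{2\ln2}$. The matrix $T$ has the eigenvalues $2n-N$ for $0\le n\le N$, with eigenprojections $P_n$ of rank $\binom Nn$.

The spectrum of $H$ is almost surely simple. We write $E_j$ for the eigenvalues, $\psi_j$ for the normalized eigenvectors, and $\mathcal N(I)$ for the number of eigenvalues in $I$. Since $-H$ is unitarily equivalent to a copy of $H$, it is enough to consider negative energies.

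Manai and Warzel \cite{MW23} proved that the eigenvectors below $-(\beta_c-\delta)N$ are localized at single sites if $\Gamma<\beta_c$ and $\delta$ is small. For $\Gamma>\beta_c$ they proved that the eigenvectors below $-(\beta_c+\delta)N$ are delocalized. They left open what happens away from the spectral edge, where a transition is expected on physical grounds \cite{LPS14,BLPS16,FFI19,BFSTV21}. That transition is the subject of this paper.

\subsection{States at extensive energies}

Near the energy $-\eps N$, with $\eps>0$, there are two families of states. The first comes from sites with $U(x)\approx-\eps N$, of which there are about $e^{N(\ln2-\eps^2/2)}$ per unit of energy. The second comes from $T$. It forms narrow \emph{paramagnetic bands} around the points
\[
e_n:=\text{the negative solution of }\ e-N/e=\Gamma(2n-N),
\]
whose spacing is $2\Gamma+o(1)$. If $\eps\le\Gamma$, such a band holds about $e^{Ns}$ states, where
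\[
s=s(\eps):=\gamma\Big(\frac{1-\lambda}2\Big),\qquad \lambda:=\min\Big\{\frac\eps\Gamma,1\Big\},\qquad \gamma(\rho):=-\rho\ln\rho-(1-\rho)\ln(1-\rho).
\]
Tunneling between sites of the first family is described by
\begin{equation}\label{eq:a}
a(\rho):=\int_0^{\min\{\rho,\rho_*\}}\arcosh\frac{\lambda}{2\sqrt{t(1-t)}}\,dt,\qquad
\rho_*:=\frac{1-\sqrt{1-\lambda^2}}2,\qquad \ell(\rho):=\frac{\gamma(\rho)}2-a(\rho).
\end{equation}
One has
\begin{equation}\label{eq:astar}
2a(\rho_*)=\ln2-s,\qquad\text{and hence}\qquad \ell(1/2)=s/2,
\end{equation}
because both sides of the first identity vanish at $\lambda=0$ and have the $\lambda$-derivative $\operatorname{artanh}\lambda$. Since $\gamma'(\rho)/2=\arcosh\big(1/(2\sqrt{\rho(1-\rho)})\big)$, the function $\ell$ is strictly increasing on $[0,1/2]$ if $\lambda<1$. It vanishes there if $\lambda=1$.

The following heuristics motivates our results. The tunneling amplitude over the distance $\rho N\le N/2$ is
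\[
g(\rho):=e^{-N(\gamma(\rho)/2+a(\rho))}.
\]
A site should therefore have $e^{N(\ell(\rho)-\eps^2/2)}$ resonant partners at that distance. This number is exponentially small for all $\rho$ exactly if $\eps>\eps_c$, where $\eps_c\in(0,\min\{\Gamma,\sqrt{\ln2}\})$ is the unique solution of
\begin{equation}\label{eq:edge}
\eps_c^2=\gamma\Big(\frac{1-\eps_c/\Gamma}{2}\Big).
\end{equation}
For $\eps\le\eps_c$, resonances first appear at the distance $\rho_1N$, and we put
\begin{equation}\label{eq:dim}
\fd=\fd(\eps):=\ln2-\gamma(\rho_1),\qquad\text{where }\rho_1\in(0,1/2]\text{ solves }\ \ell(\rho_1)=\eps^2/2 .
\end{equation}

\begin{definition}
For $b>0$ let $\mathcal G_b:=\{E\in\mathbb R:\min_n|E-e_n|\ge b\}$. A \emph{window at $\eps$} is a sequence of deterministic intervals $I=I_N$, with lengths bounded away from $0$ and $\infty$, such that $\sup_{E\in I}|E/N+\eps|\to0$. It is a \emph{gap window} if $I\subset\mathcal G_b$ for some $b>0$ independent of $N$.
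\end{definition}

Throughout, $N$ is large, and $c,C\in(0,\infty)$ denote constants which may depend on all fixed parameters.

\subsubsection{Localized regime $\eps>\eps_c$}

\begin{theorem}\label{thm:loc}
Let $\Gamma>0$, $\eps_c<\eps<\beta_c$, $b>0$ and $k:=\lfloor(\beta_c^2-s)/(\eps^2-s)\rfloor$. The following holds with probability at least $1-e^{-cN}$.
\begin{enumerate}
\item For every normalized eigenvector $\psi$ with eigenvalue $E\in\mathcal G_b\cap(-\infty,-\eps N]$ there is a set $X$ of at most $k$ sites such that, for each fixed $\rho>0$ and some $c_\rho>0$,
\begin{equation}\label{eq:loc}
\sum_{y\notin X}|\psi(y)|^2\le\frac CN,\qquad \sum_{y:\,d(y,X)\ge\rho N}|\psi(y)|^2\le e^{-c_\rho N}.
\end{equation}
If $k=1$, then $X=\{x\}$ and
\begin{equation}\label{eq:energy}
E=U(x)+\frac{\Gamma^2N}{U(x)}+\mathcal O(N^{-1/4}).
\end{equation}
\item In a given gap window at $\eps$, all but a fraction $e^{-cN}$ of the eigenvectors satisfy \eqref{eq:loc} and \eqref{eq:energy} with a single site $X=\{x\}$.
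\end{enumerate}
\end{theorem}

For $\eps>\Gamma$ there are no bands, and the condition $E\in\mathcal G_b$ is void. If also $\eps>\beta_c/\sqrt2$, then $k=1$.

\subsubsection{Delocalized regime $\eps\le\eps_c$}

Our main result shows that Theorem~\ref{thm:loc} stops at the right place, and it determines the size of the eigenvectors beyond that place.

\begin{theorem}\label{thm:deloc}
Let $\Gamma>0$, $0<\eps\le\eps_c$, and let $I$ be a gap window at $\eps$. For every $\delta>0$,
\[
\frac1{\mathcal N(I)}\sum_{j:\,E_j\in I}\ \sum_{x\in\cQ}|\psi_j(x)|^2\ \one\Big[\,|\psi_j(x)|^2\notin\big[e^{-N(\fd+\delta)},e^{-N(\fd-\delta)}\big]\Big]\ \longrightarrow\ 0
\]
in probability.
\end{theorem}

Thus all but a vanishing fraction of the eigenvectors are spread evenly, on the exponential scale, over $e^{N(\fd+o(1))}$ sites. Their participation entropy $-\sum_x|\psi(x)|^2\ln|\psi(x)|^2$ is $N(\fd+o(1))$, and their fractal dimension is $\fd/\ln2$. For $\eps<\eps_c$ we have
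\[
0<\fd=\ln2-\eps^2-2a(\rho_1)<\ln2-\eps^2/2 .
\]
These states are therefore delocalized, but they occupy an exponentially small part even of their own energy shell. Moreover $\fd(\eps)\to\fd(\eps_c)=0$ as $\eps\uparrow\eps_c$, and $\fd(\eps)\to\ln2$ as $\eps\downarrow0$.

\subsubsection{Paramagnetic bands}

\begin{theorem}\label{thm:para}
\begin{enumerate}
\item If $\beta_c<\eps\le\Gamma$, then with probability at least $1-e^{-cN}$
\[
\max_x\,\langle\delta_x,\one_{(-\infty,-\eps N]}(H)\delta_x\rangle\le2^{-N}e^{Ns+o(N)}.
\]
In particular, for $\Gamma>\beta_c$ the ground state obeys $\|\psi\|_\infty^2\le2^{-N+o(N)}$.
\item Let $0<\eps<\beta_c$ and $s>\ln2-\eps^2/2$, and let $I$ be a window at $\eps$ of length at least $3\Gamma$. With probability at least $1-e^{-cN}$, all but a fraction $e^{-cN}$ of its eigenvectors satisfy $\|\psi\|_\infty\le e^{-cN}$.
\item Let $0<\eps<\beta_c$ and $s<\ln2-\eps^2/2$; the latter is automatic if $\Gamma\le1$. Then Theorem~\ref{thm:deloc} holds for every window. So does Theorem~\ref{thm:loc}(2), with an exceptional fraction that tends to zero in probability.
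\end{enumerate}
\end{theorem}

The exponent in the first part is optimal, as one sees by taking the trace. Together, the three theorems give the phase diagram for $0<\eps<\beta_c$. In a window of length $3\Gamma$, a typical eigenvector is localized if $s<\min\{\eps^2,\ln2-\eps^2/2\}$, and it is delocalized if the strict reverse inequality holds.

\subsection{Comments}

The closest rigorous work is \cite{MW23}. Theorem~\ref{thm:loc} extends its localization theorem, which is revisited in \cite{DM26}, from a neighborhood of the ground state to the whole localized regime. The finer pointwise bounds of \cite{MW23} near the localization center are not reproduced here. The ground-state bound in Theorem~\ref{thm:para} was conjectured in \cite{MW23}. Related $\ell^p$-bounds for resolvents of QREM-type operators appear in \cite{MW25}.

Equation \eqref{eq:edge} was predicted, in a different normalization, by Faoro, Feigel'man and Ioffe \cite{FFI19}. They map the deep sites to a Rosenzweig--Porter model in which all hops have length about $N/2$; see also \cite{SK20}. Their prediction for $\fd$ is $s-\eps^2$. By \eqref{eq:astar} it is correct if and only if $\rho_1\ge\rho_*$, which holds near $\eps_c$. For small $\eps$ one has $\ell(\rho_*)/\eps^2\to\infty$, so that $\rho_1<\rho_*$ and $\fd>s-\eps^2$. Shorter hops then determine the dimension. An ergodic phase at non-zero energy density was proposed in \cite{LPS14,BFSTV21}. Our results exclude it in the gaps, and for typical eigenvectors in all windows if $\Gamma\le1$.

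Mobility edges have been established for several other models, including L\'evy matrices \cite{ABL22}, critical Erd\H os--R\'enyi graphs \cite{ADK24} and random regular graphs \cite{LL26}. Non-ergodic delocalization is known for the Rosenzweig--Porter model \cite{SW19}. In those models the hopping is random, whereas in the QREM it is deterministic.

Our proofs use the following known ideas. Treating large values of the potential through their sparseness, and Lemma~\ref{lem:bands}, follow \cite{MW20,MW23}. The weighted estimate in Section~\ref{sec:green} is of Combes--Thomas type \cite{CT73}. An effective model on the deep sites is used in the physics literature \cite{FFI19,SK20}. Localization is proved with fractional moments \cite{AM93}. The second-moment count of resonances in Section~\ref{sec:width} is inspired by \cite{AW13} and relies on Minami's inequality \cite{Min96}. The main new step is Proposition~\ref{prop:local}. It shows that tunneling amplitudes above the level width are not affected by the other deep sites, even when the regularization is almost as small as the level spacing.

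We do not treat energies of order $o(N)$, local eigenvalue statistics, or the exact dimension of excited states inside the bands. Theorem~\ref{thm:deloc} concerns most eigenvectors rather than all of them.

\section{Green function of the truncated model}\label{sec:green}

We fix $\Gamma,\eps>0$ and, without loss of generality, $b\in(0,\Gamma/2)$. We write $A\lesssim B$ if $A\le e^{o(N)}B$, uniformly in sites, energies and all other variables under consideration.

Choose $\theta=\eps N-o(N)$ such that all energies in the theorem being proved are at most $-\theta-2N/\ln N$. The sites in $\cL:=\{x:|U(x)|>\theta\}$ are called \emph{deep}. Put $W=U$ outside $\cL$. On $\cL$, let the $W(x)$ be new independent Gaussians of variance $N$, conditioned to lie in $[-\theta,\theta]$. Then $W$ is an i.i.d.\ symmetric field, independent of $\cL$ and of $U|_\cL$. We set
\[
H_0:=\Gamma T+W,\qquad V:=U-W,\qquad G(z):=(H_0-z)^{-1}.
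\]
Let $\mathcal X:=\{x:|W(x)|>N^{3/4}\}$ and $P:=\one[|T|\ge N^{3/4}]$. We call $W$ \emph{regular} if
\begin{gather}
\text{every site has at most $4\sqrt N$ neighbors in $\mathcal X$,}\label{eq:R1}\\
\|PWP\|+\|P(W^2-N)P\|\le1/N,\qquad\|PW^4P\|\le CN^2.\label{eq:R2}
\end{gather}
Property \eqref{eq:R1} fails with probability at most $2^N(2Ne^{-\sqrt N/2})^{4\sqrt N}$. For \eqref{eq:R2} we use \cite[Corollary~3.2]{MW23} with $\tau=1/2$. It applies to centered i.i.d.\ fields with variance $w_N\le N$, eighth moment $\mathcal O(N^4)$ and $\|W\|_\infty=\mathcal O(N)$. It states that, with probability at least $1-e^{-cN}$, the norms of $PWP$ and $P(W^2-w_N)P$ are at most $CN^{3/2}e^{-\sqrt N/4}$, and $\|PW^4P\|\le CN^2$. Here $N-w_N$ is exponentially small.

Hence $W$ is regular with probability at least $1-e^{-cN}$. \emph{From now on we condition on a regular $W$.} All estimates are uniform in $W$. With a constant $C_0>\Gamma+2\beta_c+\eps$, put
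\[
\mathcal R_b:=\{z\in\mathbb C:\ |z|\le C_0N,\ \ \re z\le-\theta-N/\ln N,\ \ \min_n|z-e_n|\ge b\}.
\]

\subsection{Norm estimates}

\begin{lemma}\label{lem:bands}
For $z\in\mathcal R_b$ we have $\|G(z)\|\le C$. If $e_n\le-\theta-\frac32N/\ln N$, the spectral projection $\Pi_n$ of $H_0$ for $(e_n-b,e_n+b)$ satisfies $\|\Pi_n-P_n\|=o(1)$. In particular it has rank $\binom Nn$.
\end{lemma}
\begin{proof}
Let $Q=1-P$, and let $G_Q$ be the inverse of $Q(H_0-z)Q$ on the range of $Q$. Since $QH_0Q\ge-\theta-\Gamma N^{3/4}$, we have $\|G_Q\|\le2\ln N/N$. By \eqref{eq:R2}, $\|WP\|\le C\sqrt N$ and $\|QH_0QWP\|\le CN^{5/4}$. The identity $zG_Q=-Q+G_QH_0Q$ then gives
\[
PWG_QWP=-(N/z)P+\mathcal O(N^{-1/4}\ln N).
\]
So the Schur complement of the $Q$-block is $(\Gamma T-z+N/z)P+o(1)$. The eigenvalues of the main term are $-(z-e_n)(z+N/e_n)/z$, which have modulus at least $b$. As $\|G_QWP\|=o(1)$, it follows that $G(z)=P(\Gamma T-z+N/z)^{-1}+o(1)$ in norm. Integrating over $|z-e_n|=b$ proves the second claim.
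\end{proof}

By the Schur test, the block of $T$ between $S_{d-1}(x)$ and $S_d(x)$ has norm at most $\sqrt{d(N-d+1)}$. In particular, the restriction of $T$ to a ball of fixed radius has norm $\mathcal O(\sqrt N)$.

\begin{lemma}\label{lem:near}
Let $E\in\mathcal R_b$ be real, $G=G(E)$ and $D_x:=(W(x)-E)^{-1}\in[c/N,\ln N/N]$.
\begin{enumerate}
\item Suppose $X$ meets every ball of radius $5$ in at most $C$ points, and let $X^+:=\{y:d(y,X)\le1\}$. Then $\|T\one_X\|=\mathcal O(\sqrt N)$ and $\|(G-D)\one_{X^+}\|=\mathcal O(N^{-3/2}\ln^2N)$.
\item For all $x$ we have $\|G\delta_x-D_x\delta_x\|\le CD_xN^{-1/2}$ and
\begin{equation}\label{eq:shift}
W(x)-1/G_{xx}=E-\Gamma^2N/E+\mathcal O(N^{-1/4}).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
1.~Every edge touching the $4$-neighborhood of $X$ lies in a ball $B_5(x)$ with $x\in X$, and these balls have bounded overlap. So $T$ has norm $\mathcal O(\sqrt N)$ on vectors supported in that neighborhood. Now use $G=\sum_{j=0}^3D(-\Gamma TD)^j+G(\Gamma TD)^4$.

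2.~We have $G\delta_x=D_x(\delta_x-\Gamma GT\delta_x)$ and $G_{xx}=D_x+\Gamma^2D_x^2\langle T\delta_x,GT\delta_x\rangle$. By \eqref{eq:R1},
\[
\sum_{y\in S_1(x)}D_y=-N/E+\mathcal O(N^{-1/4}),\qquad\sum_{y\in S_1(x)}D_y^2\le C/N .
\]
The first part with $X=\{x\}$ allows us to replace $GT\delta_x$ by $DT\delta_x$, and both claims follow.
\end{proof}

\subsection{Upper bounds on Hamming balls}

Let $\theta':=\min\{\theta,\Gamma N\}$, and let $r$ be the largest integer $d\le N/2$ with $2\Gamma\sqrt{d(N-d+1)}\le\theta'$. Then $r/N\to\rho_*$.

\begin{proposition}\label{prop:upper}
For $\re z\le-\theta-N/\ln N$, the restriction of $H_0-z$ to $B_r(x)$ is invertible. Let $\varphi_x(z)$ be its inverse applied to $\delta_x$, extended by zero. Then
\begin{equation}\label{eq:xi}
(H_0-z)\varphi_x=\delta_x+\xi_x\qquad\text{with}\qquad\|\xi_x\|\lesssim e^{-Na(\rho_*)}.
\end{equation}
For $z\in\mathcal R_b$ and $\rho\in[0,1]$,
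\begin{equation}\label{eq:upper}
\sum_{y:\,d(x,y)\ge\rho N}|G_{xy}(z)|^2\lesssim e^{-2Na(\rho)},\qquad
\sum_{y:\,d(x,y)\le\rho N}|G_{xy}(z)|\lesssim e^{N\ell(\min\{\rho,1/2\})}.
\end{equation}
\end{proposition}
\begin{proof}
Define an increasing sequence by $F_0=0$ and
\[
\cosh(F_d-F_{d-1})=\min\Big\{N^{1/8},\frac{\theta'}{2\Gamma\sqrt{d(N-d+1)}}\Big\},\qquad1\le d\le r.
\]
By Riemann summation, $F_d=Na(d/N)+o(N)$ uniformly. Let $F$ multiply by $F_{d(x,\cdot)}$. On $B_r(x)$, the real part of $e^FH_0e^{-F}$ is $\Gamma T_F+W$. Here $T_F$ arises from $T$ by multiplying the block between $S_{d-1}(x)$ and $S_d(x)$ by $\cosh(F_d-F_{d-1})$. The bound on these blocks gives $\Gamma\|T_F\|\le\theta$.

By \eqref{eq:R1} and the Schur test, $\|T\one_{\mathcal X}\|\le2N^{3/4}$. Deleting from $T_F$ all edges that touch $\mathcal X$ therefore costs at most $4N^{7/8}$ in norm. After the deletion, the operator is at least $-\theta$ on $\mathcal X$ and at least $-\theta-N^{3/4}$ on its complement. Hence
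\[
\re\big(e^F(H_0-z)e^{-F}\big)\ge N/\ln N-CN^{7/8}\ge1\qquad\text{on }B_r(x).
\]
This proves invertibility and $\|e^F\varphi_x\|\le1$. The vector $\xi_x$ is the part of $\Gamma T\varphi_x$ on $S_{r+1}(x)$, so $\|\xi_x\|\le\Gamma Ne^{-F_r}$. The first bound in \eqref{eq:upper} follows from $G\delta_x=\varphi_x-G\xi_x$ and Lemma~\ref{lem:bands}. The second follows by the Cauchy--Schwarz inequality on each sphere and the monotonicity of $\ell$.
\end{proof}

For a gap window $I\subset\mathcal G_b$ we introduce the domain
\[
\Omega:=\{z:\ \dist(\re z,I)<4\Gamma,\ \ |\im z|<\Gamma,\ \ \min_n|z-e_n|>b/2\}
\]
and the symmetric matrix $m$ with $m_{xy}:=\sup_{z\in\Omega}|G_{xy}(z)|$ for $x\ne y$ and $m_{xx}:=0$. By the mean value inequality on discs of radius $b/4$, \emph{the matrix $m$ also satisfies \eqref{eq:upper}.}

We write $\Av$ for the uniform average over all free site indices, and $\Av_d$ for the average over pairs at distance $d$. With $g_d:=g(\min\{d,N-d\}/N)$, we obtain
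\begin{equation}\label{eq:avm}
\Av_dm\lesssim g_d,\qquad\Av_d(m_{xy}^2)\lesssim g_d^2,\qquad\Av m\lesssim g(1/2).
\end{equation}

\subsection{Lower bounds}

\begin{proposition}\label{prop:lower}
Let $\eps<\Gamma$, let $I$ be a gap window, and let $\mathcal J\subset(0,1/2)\setminus\{\rho_*\}$ be a compact interval of positive length. There is $d=d(W,N)$ with $d/N\in\mathcal J$ and the following property. If $E$ is uniform in $I$ and $(x,y)$ is a uniform pair at distance $d$, then for every $\delta>0$ the probability of $|G_{xy}(E)|<e^{-\delta N}g_d$ tends to zero.
\end{proposition}
\begin{proof}
\emph{Case 1: $\mathcal J\subset(0,\rho_*)$.} On $B_r(x)$ the matrix $H_0-E$ is positive definite with non-positive off-diagonal entries. Hence $\varphi=\varphi_x(E)$ is positive there, and
\[
(W(y)-E)\varphi(y)=\delta_x(y)+\Gamma\sum_{y'\in S_1(y)}\varphi(y').
\]
Keeping only inward neighbors gives $\varphi\ge(c/N)^{d+1}$ on $S_d(x)$. This is $e^{-o(N)}$ for $d\le N^{3/4}+1$.

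Let $\mu_d$ be the minimum of $\varphi$ on $S_d(x)\setminus\mathcal X$, and put $\kappa_d=\mu_d/\mu_{d-1}$. For $N^{3/4}<d<r$, the equation at a minimizer and \eqref{eq:R1} give
\[
\frac{|E|+N^{3/4}}\Gamma\ge\frac{d-4\sqrt N}{\kappa_d}+(N-d-4\sqrt N)\,\kappa_{d+1}.
\]
In particular $\kappa_d\ge cd/N$ and $\kappa_{d+1}\le C$. For $\rho\in(0,\rho_*)$, let $\underline\kappa$ be the smallest limit point of $\kappa_d$ as $N\to\infty$ and $d/N\to\rho$, over all choices of $W,x,E$. Along a sequence that attains it, we find $\lambda\ge\rho/\underline\kappa+(1-\rho)\underline\kappa$. Thus $\underline\kappa$ is at least the smaller root of this quadratic inequality, which is $e^{-\gamma'(\rho)/2-a'(\rho)}$. Fatou's lemma now yields $\mu_d\gtrsim g_d$ for $d/N\in\mathcal J$.

The set $\mathcal X$ has density at most $4/\sqrt N$. The remainder $G\xi_x$ has mean square $\lesssim e^{-2N(a(\rho_*)-a(d/N))}g_d^2$ on $S_d(x)$, which is exponentially smaller than $g_d^2$. So any $d$ with $d/N\in\mathcal J$ will do.

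\emph{Case 2: $\mathcal J\subset(\rho_*,1/2)$.} Choose $n$ with $\dist(e_n,I)\le2\Gamma$. The kernel $P_n(x,y)=P_n(d)$ depends only on $d=d(x,y)$, and
\[
\nu(d):=2^N\tbinom Nd\tbinom Nn^{-1}P_n(d)^2
\]
is a probability distribution on $\{0,\dots,N\}$. In the orthonormal system $P_j\delta_x/\|P_j\delta_x\|$, multiplication by $N-2d(x,\cdot)$ is the Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{j(N-j+1)}$. Since $n/N\to(1-\lambda)/2$, the moments of $1-2d/N$ under $\nu$ converge to those of the arcsine law on $[-(1-2\rho_*),1-2\rho_*]$. Hence $\nu(d/N\in\mathcal J)\ge c$.

By Lemma~\ref{lem:bands}, $\|\Pi_n-P_n\|_{\rm HS}^2=o(1)\binom Nn$. So there is $d$ with $d/N\in\mathcal J$ such that $\nu(d)\ge N^{-2}$ and $\Av_d|\Pi_n-P_n|^2=o(1)P_n(d)^2$. By \eqref{eq:astar}, $|P_n(d)|\gtrsim g_d$. Together with \eqref{eq:avm}, all but a fraction $o(1)$ of the pairs at distance $d$ therefore satisfy
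\[
|\Pi_n(x,y)|\gtrsim g_d,\qquad\sup_\Omega|G_{xy}|\lesssim g_d .
\]
Suppose that, for such a pair, $|G_{xy}|<e^{-\delta N}g_d$ on a subset of $I$ of measure at least $\delta'>0$. The two-constants theorem in $\Omega$ then gives $|G_{xy}|\lesssim e^{-c\delta N}g_d$ on the circle $|z-e_n|=b$, with $c=c(\delta',b,\Gamma)>0$. This contradicts $\Pi_n=-\frac1{2\pi i}\oint G(z)\,dz$ for large $N$.
\end{proof}

\section{Reduction to the deep sites}\label{sec:red}

In Sections~\ref{sec:red}--\ref{sec:deloc} we assume $\eps<\beta_c$ and put
\[
p:=e^{-\eps^2N/2},\qquad M:=2^Np,\qquad M_I:=2^N\,\PP(U(x)\in I).
\]
For a window $I$ we have $M\lesssim M_I\lesssim M$. Also $\PP(x\in\cL)\lesssim p$.

\subsection{Effective Anderson model}

For real $E\in\mathcal R_b$, let $h$ be the matrix $G(E)$ with its diagonal set to zero, and write $h_x=h\delta_x$. On $\ell^2(\cL)$ consider
\[
A:=V^{-1}+G(E)=v+h,\qquad v_x:=1/V(x)+G_{xx}(E).
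\]
For $x\notin\cL$ we put $v_x=\infty$. If $H\psi=E\psi$ and $\|\psi\|=1$, then $\phi:=V\psi$ satisfies
\begin{equation}\label{eq:BS}
\psi=-G\phi,\qquad A\phi=0,\qquad c\le\|\phi\|\le CN.
\end{equation}
Conversely, every null vector of $A$ arises in this way, up to normalization.

The $v_x$ are independent. On $\mathbb R$, the law of $v_x$ has total mass $\lesssim p$ and density $\lesssim p$. By \eqref{eq:shift} and $G_{xx}\ge c/N$,
\begin{equation}\label{eq:res}
|v_x|\le N^{-3}\quad\Longrightarrow\quad U(x)=E-\Gamma^2N/E+\mathcal O(N^{-1/4}).
\end{equation}
If $E$ lies in a gap window, let $p_x$ be the maximum of the density of $v_x$ on $[-N^{-3},N^{-3}]$. On this interval $U(x)$ varies by $\mathcal O(1/N)$. So the density equals $(1+o(1))p_x$ there, and $p\lesssim p_x\lesssim p$.

For $\eta\ge0$ and $X\subset\cQ$, let $R^X=R^X(\eta)$ be the inverse of $A-i\eta$ restricted to $\cL\setminus X$, extended by zero. We abbreviate $R=R^\emptyset$, $R^{xy}=R^{\{x,y\}}$, and so on. These matrices are symmetric, and $\im R^X=\eta(R^X)^*R^X$. For $u\notin X$, Schur's formula gives
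\begin{equation}\label{eq:schur}
\begin{gathered}
R^X_{uu}=\big(v_u-i\eta-\langle h_u,R^{X\cup u}h_u\rangle\big)^{-1},\qquad R^X\delta_u=R^X_{uu}\big(\delta_u-R^{X\cup u}h_u\big),\\
(R^X\xi)(u)=R^X_{uu}\big(\xi(u)-\langle h_u,R^{X\cup u}\xi\rangle\big).
\end{gathered}
\end{equation}
Let $\EE_u$ integrate over $v_u$ only, and let $\alpha:=1-1/N$. There is $\bar p$ with $p\le\bar p\lesssim p$ such that
\begin{equation}\label{eq:apriori}
\EE_u|R^X_{uu}(\eta)|\le\bar p\quad\text{for }\eta\ge4^{-N},\qquad\EE_u|R^X_{uu}(0)|^\alpha\le\bar p .
\end{equation}
Removing sites is the same as conditioning them not to be deep. Hence, for $|X'|\le2$ and non-negative $F$,
\begin{equation}\label{eq:remove}
\EE F(R^{X\cup X'})\le2\,\EE\big[F(R^X)\,\one[X'\cap\cL=\emptyset]\big].
\end{equation}

Put $\Sigma_x(\eta):=\langle h_x,R^xh_x\rangle$, and fix all variables except $U(x)$. For $E$ outside a finite set, $E$ is an eigenvalue of $H$ exactly if $v_x=\Sigma_x(0)$. Equivalently, $U(x)$ equals $\hat U_x(E):=W(x)+(\Sigma_x(0)-G_{xx})^{-1}$. Since $\partial E_j/\partial U(x)=|\psi_j(x)|^2$, a change of variables gives the usual spectral averaging formula
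\begin{equation}\label{eq:average}
\EE\sum_{E_j\in\mathcal E}\sum_{x\in\cL}|\psi_j(x)|^2F_x(E_j)=\sum_x\int_{\mathcal E}\EE\big[\varrho(\hat U_x(E))F_x(E)\big]\,dE .
\end{equation}
Here $\mathcal E\subset\mathcal R_b\cap\mathbb R$, the function $F_x\ge0$ does not depend on $U(x)$, and $\varrho\lesssim p$ is the density of $U(x)$ restricted to $|U(x)|>\theta$.

\subsection{Counting eigenvalues}

\begin{lemma}\label{lem:count}
Let $I$ be a window with endpoints in $\mathcal G_b$. With probability at least $1-e^{-cN}$:
\begin{enumerate}
\item every normalized eigenvector with eigenvalue in $\mathcal R_b$ satisfies $\|\one_{\cL^c}\psi\|\le C\ln N/\sqrt N$;
\item $\mathcal N(I)=\sum_{e_n\in I}\binom Nn+(e^{\Gamma^2}+o(1))M_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.~By a union bound, we may assume that $\cL$ meets every ball of radius $5$ in at most $C$ points. The eigenvalue equation gives
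\[
(H_0-E)\one_{\cL^c}\psi=\Gamma\big(\one_\cL T\one_{\cL^c}-\one_{\cL^c}T\one_\cL\big)\psi .
\]
The right side is supported on $\cL^+$ and has norm $\mathcal O(\sqrt N)$. Apply Lemma~\ref{lem:near}(1).

2.~Let $E$ be an endpoint of $I$, and let $n_\pm$ count positive and negative eigenvalues. Taking both Schur complements of $\left(\begin{smallmatrix}H_0-E&\one_\cL\\\one_\cL&-V^{-1}\end{smallmatrix}\right)$ shows that
\[
n_-(H-E)=n_-(H_0-E)+n_+(A)-n_+(V).
\]
We have $\EE\|\one_\cL h\one_\cL\|_{\rm HS}^2\lesssim Mp$. Outside an event of probability $\lesssim\sqrt p$, the matrix $\one_\cL h\one_\cL$ is thus a sum of a matrix of norm at most $N^{-3}$ and a matrix of rank at most $M\sqrt p$. Up to this rank, $n_+(A)$ lies between the two numbers $\#\{x\in\cL:v_x>\pm N^{-3}\}$. By \eqref{eq:shift}, up to the same error, $n_+(A)-n_+(V)$ lies between the numbers
\[
\#\{x:U(x)<E-\Gamma^2N/E\mp CN^{-1/4}\}.
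\]
These are binomial variables with means of order $M_I$, so they concentrate. The shift by $-\Gamma^2N/E=\Gamma^2/\eps+o(1)$ multiplies the Gaussian density by $e^{\Gamma^2}+o(1)$. Subtract the formulas for the two endpoints and use Lemma~\ref{lem:bands}.
\end{proof}

\section{Localization regime}\label{sec:loc}

Let $\eps_c<\eps<\beta_c$ and $\eta=0$.

\subsection{Clusters of resonances}

By H\"older's inequality, \eqref{eq:upper} and \eqref{eq:astar},
\[
q:=\bar p\,\sup_{E}\max_x\sum_y|h_{xy}|^\alpha\lesssim e^{-N(\eps^2-s)/2},
\]
which is exponentially small. For $X\subset\cQ$ define $L(X):=\sum_{y\in X}\|R^Xh_y\|_1$, with $L(X)=\infty$ if the inverse does not exist.

\begin{lemma}\label{lem:tree}
Let $k\in\mathbb N$ and $\vartheta\in(0,1)$. Let $\mathcal B_k(x,E)$ be the event that $L(X)\ge\vartheta$ for all $X\ni x$ with $|X|\le k$. This event does not depend on $U(x)$, and $\PP(\mathcal B_k(x,E))\le C_k(q/\vartheta)^k$.
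\end{lemma}
\begin{proof}
By \eqref{eq:schur},
\begin{equation}\label{eq:step}
\|R^Xh_y\|_1\le\sum_{u\notin X}|h_{yu}|\,|R^X_{uu}|\,\big(1+\|R^{X\cup u}h_u\|_1\big).
\end{equation}
The last factor does not depend on $v_u$. Take the power $\alpha$ term by term and use \eqref{eq:apriori}. Downward induction on $|X|$ gives $\EE\|R^Xh_y\|_1^\alpha\le q(1+2q)\le2q$.

On $\mathcal B_k(x,E)$, if $x\in X$ and $|X|<k$, the last factor in \eqref{eq:step} is at most $2L(X\cup u)/\vartheta$. Iterating from $X=\{x\}$, we obtain on this event
\[
1\le\Big(\frac2\vartheta\Big)^k\sum_{u_2,\dots,u_k}\ \prod_{j=1}^{k-1}\Big(\sum_{y\in X_j}|h_{yu_{j+1}}|\,|R^{X_j}_{u_{j+1}u_{j+1}}|\Big)\,L(X_k),
\]
where $X_j=\{x,u_2,\dots,u_j\}$ and the sites are distinct. Take the power $\alpha$ term by term again. Integrate over $v_{u_2},\dots,v_{u_k}$ in this order, and then over the remaining variables. At each step the variable occurs in only one of the remaining factors. The result is at most $(2/\vartheta)^k\,2\,k!\,q^k$.
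\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}

Let $\vartheta=e^{-\delta N}$ with a small $\delta>0$. Call an eigenvector \emph{$k$-localized} if $\phi=V\psi$ satisfies $\|\one_{X^c}\phi\|_1\le\vartheta\|\phi\|_\infty$ for some $X$ with $|X|\le k$.

The equation $A\phi=0$ implies $\one_{X^c}\phi=-\sum_{y\in X}\phi(y)R^Xh_y$ whenever $R^X$ exists. So if $\psi_j$ is not $k$-localized, then $\mathcal B_k(x,E_j)$ occurs for every $x$. On the event of Lemma~\ref{lem:count}(1) we have $\|\one_\cL\psi_j\|^2\ge1/2$. By \eqref{eq:average} and Lemma~\ref{lem:tree}, the number of eigenvectors with eigenvalue in $\mathcal R_b$ that are not $k$-localized has, on that event, expectation
\[
\lesssim M(q/\vartheta)^k\lesssim\exp\Big(\frac N2\big(\beta_c^2-\eps^2-k(\eps^2-s)+2k\delta\big)\Big).
\]
For the $k$ of the theorem and small $\delta$, this is exponentially small. For $k=1$ it is exponentially smaller than $M$, and hence than $\mathcal N(I)$ by Lemma~\ref{lem:count}(2). Moreover, $\|H\|\le C_0N$ outside an exponentially unlikely event.

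It remains to describe a $k$-localized eigenvector. By \eqref{eq:BS},
\[
\Big\|\psi+\sum_{x\in X}\phi(x)G\delta_x\Big\|\le CN\vartheta .
\]
The eigenvalue equation gives $|(U(x)-E)\psi(x)|\le\Gamma\sqrt N$, so that $|\phi(x)|D_x\le1+\Gamma\sqrt ND_x\le2$. Now \eqref{eq:loc} follows from Lemma~\ref{lem:near}(2) and \eqref{eq:upper}. If $X=\{x\}$, the $x$-th row of $A\phi=0$ shows that $|v_x|\le C\vartheta$. Then \eqref{eq:res} gives \eqref{eq:energy}. \qed

\section{Delocalization regime}\label{sec:deloc}

Let $0<\eps\le\eps_c$, and let $I$ be a gap window. We treat $E$ as a uniform random variable in $I$. The symbols $\bE$ and $\bP$ include the average over $E$. By \eqref{eq:dim},
\begin{equation}\label{eq:w}
w:=g(\rho_1)=p\,e^{-2Na(\rho_1)}\qquad\text{satisfies}\qquad pw=e^{-N\gamma(\rho_1)},\quad Mw=e^{N\fd}.
\end{equation}
Our goal is to show that $w$ is the typical size of the level width
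\[
J_x(\eta):=\eta+\im\Sigma_x(\eta)=\eta\big(1+\|R^xh_x\|^2\big)
\]
for $\eta$ down to almost the level spacing $1/M$. Note that $J_x(\eta)/\eta$ is non-increasing in $\eta$.

\subsection{Preliminary estimates}

Write $|R|=|A-i\eta|^{-1}$. The spectral theorem gives
\begin{equation}\label{eq:dyadic}
|R(\eta)|\le C\one_\cL+C\sum_{j\ge0:\ 2^j\eta\le1}\im R(2^j\eta).
\end{equation}

\begin{lemma}\label{lem:trace}
For $4^{-N}\le\eta\le1$ we have $\EE\tr|R|\lesssim M$. If also $\eta\ge1/M$, then $\EE(\tr|R|)^k\lesssim M^k$ for every fixed $k$.
\end{lemma}
\begin{proof}
We argue as in \cite{CGK09}. Let $\Theta=\im\tr R(\eta')$ and $\Theta^u=\im\tr R^u(\eta')$ with $\eta'\ge\eta$. Interlacing gives $|\Theta-\Theta^u|\le2/\eta'$. By \eqref{eq:apriori} and \eqref{eq:remove},
\[
\EE\Theta^k\le\sum_u\EE\big[|R_{uu}|(\Theta^u+2/\eta')^{k-1}\big]\le2^{N+1}\bar p\ \EE(\Theta+2/\eta')^{k-1}.
\]
Induction on $k$ and \eqref{eq:dyadic} finish the proof, since $\EE|\cL|^k\lesssim M^k$.
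\end{proof}

Since $\|h\|\le C$, we have $\sum_y\langle h_y,|R|h_y\rangle\le C\tr|R|$. Hence, by \eqref{eq:remove},
\begin{equation}\label{eq:sigma}
\Av\bE|\Sigma_y(\eta)|\le\Av\bE\langle h_y,|R^y|h_y\rangle\lesssim p\qquad(4^{-N}\le\eta\le1).
\end{equation}

The next lemma transfers smallness from the distance $N/2$ to all macroscopic distances.

\begin{lemma}\label{lem:circles}
For $\kappa\in(0,1/2)$ there is $c>0$ with the following property. If a matrix $\mathsf k$ on $\cQ$ has non-negative entries, trace norm at most $2^N$, and $\Av\mathsf k\le e^{-\kappa N}$, then $\Av_d\mathsf k\le(N+1)e^{-cN}$ for $\kappa\le d/N\le1-\kappa$.
\end{lemma}
\begin{proof}
For $\tau\in\mathbb C$, the matrix $T_\tau=\sum_n\tau^nP_n$ has the entries $(\frac{1+\tau}2)^{N-d}(\frac{1-\tau}2)^d$, where $d=d(x,y)$. Consider the polynomial
\[
\Phi(\tau):=2^{-N}\tr T_\tau\mathsf k=\sum_d\binom Nd\Big(\frac{1+\tau}2\Big)^{N-d}\Big(\frac{1-\tau}2\Big)^d\Av_d\mathsf k .
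\]
For $|\tau|\le1$ we have $|\Phi|\le1$. For $|\tau|\le\kappa/2$ we have $|\Phi|\le(1+\kappa/2)^N\Av\mathsf k\le e^{-\kappa N/2}$. Hadamard's three-circles theorem gives $|\Phi|\le e^{-cN}$ for $|\tau|\le1-2\kappa$. At $\tau=1-2d/N$ all terms of the sum are non-negative, and the weight of the $d$-th one is at least $1/(N+1)$.
\end{proof}

We also need formulas for two sites $u\ne u'$. If both are deep, the corresponding $2\times2$ block of $R$ is $\mathsf R=(\operatorname{diag}(v_u,v_{u'})-\mathsf S)^{-1}$. The matrix $\mathsf S$ does not depend on $v_u,v_{u'}$, and $\im\mathsf S$ is the corresponding block of $\eta+\im(hR^{uu'}h)$. We have
\begin{gather}
R_{uu'}=-R_{uu}R^u_{u'u'}\big(h_{uu'}-\langle h_u,R^{uu'}h_{u'}\rangle\big),\label{eq:off}\\
\im R_{uu}\im R_{u'u'}=\det\im\mathsf R+(\im R_{uu'})^2,\qquad\det\im\mathsf R=|R_{uu}R^u_{u'u'}|^2\det\im\mathsf S .\label{eq:det}
\end{gather}
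Minami's inequality \cite{Min96,GV07} states that, for $\im\mathsf S>0$,
\begin{equation}\label{eq:minami}
\iint_{\mathbb R^2}\det\im\mathsf R\ dv_u\,dv_{u'}\le\pi^2 .
\end{equation}

\subsection{Stability of the tunneling amplitudes}

Define
\[
t_{xy}:=\bE|\langle h_x,R^{xy}h_y\rangle|\quad(x\ne y),\qquad t_{xx}:=0,\qquad
Y:=\Av_y\sqrt{\eta+\im\langle h_y,Rh_y\rangle}.
\]
In the last formula the average is over the site $y$. By \eqref{eq:off} and \eqref{eq:apriori},
\begin{equation}\label{eq:two}
\bE|R_{uu'}|\le\bar p^2(m+t)_{uu'}\qquad(u\ne u').
\end{equation}

\begin{proposition}\label{prop:local}
Let $1/M\le\eta\le w$.
\begin{enumerate}
\item We have $\bE Y^2\lesssim w$, and $\Av_dt\lesssim g_d+w$ for all $d$.
\item Let $\eps<\eps_c$ and $\kappa\in(0,1/2)$. There is $c>0$ such that, for $\eta\ge e^{\kappa N}/M$ and $\kappa\le d/N\le1-\kappa$,
\[
\Av_dt\le e^{-cN}(g_d+w).
\]
\end{enumerate}
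\end{proposition}
\begin{proof}
Fix $\rho_0\in(0,\rho_1)$. Write $h=h^{\rm n}+f$, where the near part $h^{\rm n}$ keeps the entries with $d(x,y)\le\rho_0N$, and $f$ is the far part. Put
\[
\sN_{xy}:=2\bar p\,m_{xy}\one[d(x,y)\le\rho_0N],\qquad\sK:=\sum_{j\ge0}\sN^j,\qquad w_0:=p\,e^{-2Na(\rho_0)}\ge w .
\]
By \eqref{eq:upper}, the maximal row sum $q$ of the symmetric matrix $\sN$ satisfies $q\lesssim e^{-N(\ell(\rho_1)-\ell(\rho_0))}$. It is exponentially small. Hence $\sK-1$ has row sums, column sums and norm at most $2q$. Finally let
\[
B_{xy}:=\langle f_x,Rf_y\rangle,\qquad\omega_x:=\langle f_x,|R|f_x\rangle^{1/2},\qquad\text{so that}\quad|B_{xy}|\le\omega_x\omega_y .
\]

\medskip\noindent\emph{Step 1: Averaging over the energy.} We claim that
\begin{equation}\label{eq:omega}
\bE\,\omega_x^2\lesssim w_0\qquad\text{for every }x.
\end{equation}
Fix the deep variables and $\eta'\in[\eta,1]$. For $z\in\Omega$ with $\im z\le0$, the matrix $A(z)=V^{-1}+G(z)$ satisfies
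\[
\im A(z)=(\im z)\,\one_\cL G(z)^*G(z)\one_\cL\le-cN^{-2}|\im z| .
\]
So $f_x(z)^{\mathsf T}(A(z)-i\eta')^{-1}f_x(z)$ is analytic there, and it is bounded by
\[
\frac{\sigma_x}{\eta'+cN^{-2}|\im z|},\qquad\sigma_x:=\sum_{y\in\cL:\ d(x,y)>\rho_0N}m_{xy}^2 .
\]
Replace $I$ by the other three sides of the rectangle of height $b/4$ below it. This gives $\int_I\im\langle f_x,R(\eta')f_x\rangle\,dE\le CN^3\sigma_x$. Since $\EE\sigma_x\lesssim w_0$ by \eqref{eq:upper}, the claim follows from \eqref{eq:dyadic}.

\medskip\noindent\emph{Step 2: Summing the near hops.} For $x\ne y$ let
\[
t'_{xy}:=\bE|\langle f_x,R^{xy}h_y\rangle|,\qquad t^0_{xy}:=\bE|\langle f_x,R^{xy}f_y\rangle|,
\]
and let both matrices vanish on the diagonal. By \eqref{eq:schur},
\[
\langle h_x,R^{xy}h_y\rangle=\langle f_x,R^{xy}h_y\rangle+\sum_{u\ne x,y}h^{\rm n}_{xu}R^{xy}_{uu}\big(h_{uy}-\langle h_u,R^{xyu}h_y\rangle\big).
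\]
Integrate over $v_u$ and use \eqref{eq:remove}. This gives the entrywise inequality $t\le t'+\sN(m+t)$. The same expansion at $y$ gives $t'\le t^0+(m+t')\sN$. Therefore
\begin{equation}\label{eq:KK}
m+t\le\sK(m+t^0)\sK,\qquad\text{where}\quad t^0_{xy}\le2\,\bE\big[\one[y\notin\cL]\,|B_{xy}|\big]\lesssim w_0 .
\end{equation}
In particular $\Av(m+t)\lesssim w_0$.

Given $d$, let $\rho=\min\{d,N-d\}/N$, and split $m=m'+m''$ at the distance $\rho N$. By \eqref{eq:upper}, the entries of $\sK m'\sK-m'$ sum to $\lesssim q2^Ne^{N\ell(\rho)}$, and $\|\sK m''\sK-m''\|_{\rm HS}\lesssim q2^{N/2}e^{-Na(\rho)}$. There are $2^N\binom Nd$ pairs at distance $d$, so
\begin{equation}\label{eq:t}
\Av_dt\lesssim q\,g_d+\Av_d(\sK t^0\sK)\lesssim q\,g_d+w_0 .
\end{equation}

\medskip\noindent\emph{Step 3: The bound on $Y$.} Let $Z:=\Av\sqrt{\im R_{uu}}$. The triangle inequality for $\sqrt\eta\,\|Rh_y\|$ gives
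\[
Y\le\sqrt\eta+\Av\omega_y+qZ/\bar p .
\]
For $u\ne u'$, \eqref{eq:det} implies
\[
\sqrt{\im R_{uu}\im R_{u'u'}}\le|R_{uu'}|+|R_{uu}R^u_{u'u'}|\sqrt{\im\mathsf S_{uu}\im\mathsf S_{u'u'}} .
\]
In the last term, integrate over $v_u$, then over $v_{u'}$, and use \eqref{eq:remove}. Together with \eqref{eq:two} and the terms $u=u'$, this yields
\[
\bE Z^2\le\bar p^2\big(2\,\bE Y^2+\Av(m+t)+1/M\big).
\]
As $\bE Y^2$ is finite and $q\to0$, we conclude that $\bE Y^2\lesssim w_0$. Neither $Y$ nor $t$ depends on $\rho_0$. Letting $\rho_0\uparrow\rho_1$ here and in \eqref{eq:t} proves the first part.

\medskip\noindent\emph{Step 4: Smallness of $B$ at typical pairs.} Now assume $\eps<\eps_c$ and $\eta\ge e^{\kappa N}/M$. We claim that there is $c_1>0$, independent of $\rho_0$, such that
\begin{equation}\label{eq:typical}
\Av\bE\big[\one[y\notin\cL]\,|B_{xy}|\big]\lesssim w_0e^{-c_1N}.
\end{equation}
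Let $\zeta_{xy}:=f_{xy}-\langle f_x,R^yh_y\rangle$ and $\Xi:=\Av\bE|\zeta_{xy}|$. The variable $\zeta_{xy}$ does not depend on $v_y$, and $(Rf_x)(y)=R_{yy}\zeta_{xy}$. If $|\Sigma_y|\le N^{-4}$, the lower bound on the density of $v_y$ gives $\EE_y|R_{yy}|^2\gtrsim p/J_y$. Since $\eta\|Rf_x\|^2\le\omega_x^2$, we obtain from \eqref{eq:omega}
\begin{equation}\label{eq:ward}
\Av\bE\Big[\one[|\Sigma_y|\le N^{-4}]\,\frac{|\zeta_{xy}|^2}{J_y}\Big]\lesssim\frac{w_0}{M\eta}\le w_0e^{-\kappa N}.
\end{equation}
Call $y\notin\cL$ \emph{good} if $|\Sigma_y|\le N^{-4}$ and $J_y\le e^{\kappa N/2}Y^2$, and \emph{bad} otherwise. The Cauchy--Schwarz inequality, \eqref{eq:ward} and Step~3 give
\[
\Av\bE\big[\one[y\text{ good}]\,|\zeta_{xy}|\big]\lesssim w_0e^{-\kappa N/4}.
\]

For $y\notin\cL$ we have $R^y=R$. By the definition of $Y$, at most a fraction $e^{-\kappa N/4}$ of the sites is bad because of the second condition. If $\tr|R|\le M/\sqrt p$, a fraction $\lesssim\sqrt p$ is bad because of the first. By Lemma~\ref{lem:trace}, this trace bound fails with probability smaller than any exponential. The failure event is negligible, since $|B_{xy}|\le C/\eta\le C2^N$. From $|B_{xy}|\le\omega_x\omega_y$ and the Cauchy--Schwarz inequality in $y$, we get
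\[
\Av\bE\big[\one[y\text{ bad}]\,|B_{xy}|\big]\lesssim w_0\big(e^{-\kappa N/8}+p^{1/4}\big).
\]

Finally, for $y\notin\cL$,
\[
\zeta_{xy}+B_{xy}=f_{xy}-\sum_uh^{\rm n}_{yu}R_{uu}\zeta_{xu}.
\]
The modulus of the right side has averaged expectation at most $\Av m+q\Xi$. Here $\Av m\lesssim g(1/2)$ is exponentially smaller than $w$, because $\rho_1<1/2$. Since $\Xi\le2\Av\bE[\one[y\notin\cL]|\zeta_{xy}|]$, the last three displays give $\Xi\le e^{o(N)}w_0e^{-c_1N}+2q\Xi$. Hence $\Xi\lesssim w_0e^{-c_1N}$, and the last display then yields \eqref{eq:typical}.

\medskip\noindent\emph{Step 5: All macroscopic distances.} With the convention $0/0=0$, let
\[
\mathsf k_{xy}:=\bE\Big[\one[y\notin\cL]\,\frac{|B_{xy}|^2}{\omega_x\omega_y}\Big].
\]
By polar decomposition of $R$, we can write $B_{xy}=\langle\chi_x,\chi'_y\rangle$ with $\|\chi_x\|=\|\chi'_x\|=\omega_x$. So $|B_{xy}|^2/(\omega_x\omega_y)$ is the inner product of $\chi_x\otimes\overline{\chi_x}/\omega_x$ and $\chi'_y\otimes\overline{\chi'_y}/\omega_y$, which have the norms $\omega_x$ and $\omega_y$. It follows that the trace norm of $\mathsf k$ is at most $\sum_x\bE\,\omega_x^2\lesssim2^Nw_0$. By \eqref{eq:typical}, $\Av\mathsf k\lesssim w_0e^{-c_1N}$. Both bounds also hold for $\sK\mathsf k\sK$, so Lemma~\ref{lem:circles} applies to a multiple of that matrix.

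By \eqref{eq:KK} and the Cauchy--Schwarz inequality, $t^0_{xy}\lesssim(w_0\mathsf k_{xy})^{1/2}$. Another use of that inequality gives
\[
\Av_d(\sK t^0\sK)\lesssim\big(w_0\Av_d(\sK\mathsf k\sK)\big)^{1/2}\lesssim w_0e^{-c_2N}\qquad(\kappa\le d/N\le1-\kappa),
\]
with $c_2>0$ independent of $\rho_0$. Choose $\rho_0$ so close to $\rho_1$ that $w_0\le we^{c_2N/2}$. The first inequality in \eqref{eq:t} completes the proof.
\end{proof}

\subsection{Lower bound on the level width}\label{sec:width}

\begin{proposition}\label{prop:width}
Let $\eps<\eps_c$, $0<\kappa<\min\{\fd,\rho_1\}$ and $\eta=e^{\kappa N}/M$. For every $\delta>0$,
\[
\Av\bP\big(J_x(\eta)<we^{-\delta N}\big)\to0 .
\]
\end{proposition}
\begin{proof}
We lower $\eta$ from $w$ to $e^{\kappa N}/M$ in finitely many steps. Throughout, $\eta$ lies between these two values.

\medskip\noindent\emph{Step 1: Two sites on a sphere.} For $\rho_1\le d/N\le1/2$ let
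\[
\Lambda_d:=\Av\ \binom Nd^{-2}\sum_{y,y'\in S_d(x)}\bE|R_{yy'}| ,
\]
where the average is over $x$. We claim that there is $c_3>0$ such that
\begin{equation}\label{eq:Lambda}
\Lambda_d\lesssim p\,e^{-N\gamma(d/N)}\qquad\text{whenever }\gamma(d/N)-\gamma(\rho_1)\le c_3 .
\end{equation}
Let $\nu'$ be the law of the distance $d'$ between two independent uniform points of $S_d(x)$. By \eqref{eq:two},
\[
\Lambda_d\le\bar p\binom Nd^{-1}+\bar p^2\sum_{d'\ge1}\nu'(d')\Av_{d'}(m+t).
\]
In view of \eqref{eq:w}, it suffices to bound each term of the last sum by $\lesssim we^{-c_3N}$.

Put $\rho'=\min\{d',N-d'\}/N$. The variable $d'/2$ is hypergeometric, and the mean of $d'/N$ lies in $[2\rho_1(1-\rho_1),1/2]$. Since $2\rho_1(1-\rho_1)>\rho_1$, Hoeffding's inequality gives $\alpha_0,c_0>0$ with $\nu'(\rho'\le\rho_1+\alpha_0)\le e^{-c_0N}$. Choose $\alpha_1>0$ with $g(\rho_1-\alpha_1)\le we^{c_0N/2}$. We use \eqref{eq:avm} and Proposition~\ref{prop:local} in three ranges.
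\begin{itemize}
\item If $\rho'>\rho_1+\alpha_0$, then $\Av_{d'}(m+t)\le we^{-cN}$.
\item If $\rho_1-\alpha_1\le\rho'\le\rho_1+\alpha_0$, the term is $\lesssim e^{-c_0N}g(\rho_1-\alpha_1)\le we^{-c_0N/2}$.
\item If $\rho'<\rho_1-\alpha_1$, we use $\nu'(d')\le\binom N{d'}/\binom Nd$. The term is then $\lesssim e^{N(\ell(\rho')-\gamma(\rho_1))}=we^{-N(\ell(\rho_1)-\ell(\rho'))}$.
\end{itemize}
This proves \eqref{eq:Lambda}.

\medskip\noindent\emph{Step 2: Choice of parameters.} Since $\ell$ is strictly increasing, $\gamma(\rho)-\gamma(\rho_1)>2a(\rho)-2a(\rho_1)\ge0$ for $\rho\in(\rho_1,1/2)$. Take $\rho\ne\rho_*$ close to $\rho_1$, and take $\delta$ strictly between these two differences. In this way $\delta$ can be made arbitrarily small, so it is enough to prove the proposition for such $\delta$. There are a compact interval $\mathcal J\not\ni\rho_*$ around $\rho$ and $\delta'>0$ such that, on $\mathcal J$,
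\begin{equation}\label{eq:param}
\delta+\delta'\le\gamma-\gamma(\rho_1)\le c_3,\qquad 2a-2a(\rho_1)\le\delta-4\delta' .
\end{equation}
If $\rho$ is close enough to $\rho_1$ and $\delta'$ is small, Proposition~\ref{prop:local}(2) also gives
\begin{equation}\label{eq:tsmall}
\Av_dt\le e^{-2\delta'N}g_d\qquad(d/N\in\mathcal J).
\end{equation}
Let $d$ be given by Proposition~\ref{prop:lower}, and put $w':=we^{-\delta N}$. We will prove the implication
\begin{equation}\label{eq:improve}
\Av\bP\big(J_y(\eta)<w'\big)\to0\quad\Longrightarrow\quad\Av\bP\big(J_x(\eta)<e^{\delta'N}w'\big)\to0 .
\end{equation}
The hypothesis holds at $\eta=w$, because $J_y\ge\eta$. By the monotonicity of $J_x(\eta)/\eta$, the conclusion at $\eta$ implies the hypothesis at any $\eta'\in[e^{-\delta'N}\eta,\eta]$. So a bounded number of applications of \eqref{eq:improve} proves the proposition.

\medskip\noindent\emph{Step 3: Most spheres contain many resonances.} For $y\in S_d(x)$, let $\mathcal F_{xy}$ be the event that
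\[
x\notin\cL,\quad|h_{xy}|\ge e^{-\delta'N}g_d,\quad|\langle h_x,R^{xy}h_y\rangle|\le\frac{|h_{xy}|}{2N},\quad|\Sigma_y|\le N^{-4},\quad J_y\ge w'.
\]
It does not depend on $v_y$. Proposition~\ref{prop:lower}, \eqref{eq:tsmall}, \eqref{eq:sigma} and the hypothesis in \eqref{eq:improve} show that $\Av_d\bP(\mathcal F_{xy})\to1$. Define
\[
\mu_{xy}:=\frac{\im R_{yy}}{\pi p_y}\ \one\big[\mathcal F_{xy},\ |v_y|\le N^{-3},\ |R_{yy}|\le N\im R_{yy}\big],\qquad Z_x:=\binom Nd^{-1}\sum_{y\in S_d(x)}\mu_{xy}.
\]
As a function of $v_y$, the quantity $\im R_{yy}/\pi$ is the Cauchy density with center $\re\Sigma_y$ and width $J_y$. On $\mathcal F_{xy}$, the last two conditions in $\mu_{xy}$ hold whenever $|v_y-\re\Sigma_y|\le\sqrt NJ_y$. Hence $\EE_y\mu_{xy}=(1+o(1))\one[\mathcal F_{xy}]$, and $\Av\bE Z_x\to1$.

If $\mu_{xy}\mu_{xy'}\ne0$, then $|\im R_{yy'}|\le(\im R_{yy}\im R_{y'y'})^{1/2}\le1/w'$. By \eqref{eq:det} and \eqref{eq:minami},
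\[
\bE\,\mu_{xy}\mu_{xy'}\le1+\bE\frac{|R_{yy'}|}{\pi^2w'p_yp_{y'}} .
\]
This also holds for $y=y'$. By \eqref{eq:Lambda}, \eqref{eq:w} and \eqref{eq:param}, $\Lambda_d/(p^2w')\lesssim e^{-\delta'N}$. Therefore $\Av\bE Z_x^2\le1+o(1)$. We conclude that $Z_x\to1$ in probability for a uniform site $x$.

\medskip\noindent\emph{Step 4: Resonances produce width.} On $\mathcal F_{xy}$ we have $R^x=R$ and
\[
(Rh_x)(y)=R_{yy}\big(h_{xy}-\langle h_x,R^{xy}h_y\rangle\big).
\]
The vector $h_x$ is real. So, if $\mu_{xy}\ne0$,
\[
|\im(Rh_x)(y)|\ge\tfrac12|h_{xy}|\im R_{yy}\gtrsim e^{-\delta'N}g_d\,p\,\mu_{xy}.
\]
Let $\chi$ be the vector on $S_d(x)$ with entries $\binom Nd^{-1}\operatorname{sign}\im(Rh_x)(y)$. With probability tending to one, $x\notin\cL$ and
\[
\langle\chi,(\im R)h_x\rangle\gtrsim e^{-\delta'N}g_d\,p,\qquad\langle\chi,(\im R)\chi\rangle\le e^{\delta'N/2}\Lambda_d .
\]
The first bound is Step~3, and the second is Markov's inequality. The Cauchy--Schwarz inequality for the non-negative form $\im R$, together with \eqref{eq:Lambda} and \eqref{eq:param}, gives
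\[
J_x\ge\frac{\langle\chi,(\im R)h_x\rangle^2}{\langle\chi,(\im R)\chi\rangle}\gtrsim p\,e^{-2Na(d/N)-5\delta'N/2}\ge e^{3\delta'N/2}w' .
\]
This proves \eqref{eq:improve}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deloc}}

Let $K_x(E):=1+\|R^x(0)h_x\|^2$. We first show that, for uniform $x$ and $E$,
\begin{equation}\label{eq:K}
N^{-1}\ln K_x\to\fd\qquad\text{in probability.}
\end{equation}
Let $\Delta_x$ be the distance from $0$ to the spectrum of $A$ restricted to $\cL\setminus\{x\}$. The spectral theorem gives
\[
J_x(\eta)/\eta\le K_x\le(1+\eta^2/\Delta_x^2)\,J_x(\eta)/\eta .
\]
The lower bound in \eqref{eq:K} is trivial if $\eps=\eps_c$. Otherwise it follows from Proposition~\ref{prop:width}, since $\kappa$ and $\delta$ are arbitrarily small. For the upper bound take $\eta=1/M$. By \eqref{eq:remove} and Proposition~\ref{prop:local}(1), $\Av\bE\sqrt{J_x}\lesssim\sqrt w$. By \eqref{eq:apriori} we have the Wegner estimate
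\[
\PP(\Delta_x\le\eta')\le2\eta'\,\EE\im\tr R^x(\eta')\lesssim M\eta'\qquad(\eta'\ge4^{-N}).
\]
Taking $\eta'=e^{-\kappa N}/M$ with small $\kappa$ completes the proof of \eqref{eq:K}.

If $\Delta_x\ge4^{-N}$, then $|\Sigma_x(0)|\le\sqrt2\,\langle h_x,|R^x(4^{-N})|h_x\rangle$. Hence \eqref{eq:sigma} and the Wegner estimate give
\begin{equation}\label{eq:sigma0}
\Av\bP\big(|\Sigma_x(0)|>N^{-3}\big)\lesssim p .
\end{equation}

Let $F_x(E)=0$ if $R^x(0)$ exists, $|\Sigma_x(0)|\le N^{-3}$ and $|N^{-1}\ln K_x-\fd|\le\delta/2$. Let $F_x(E)=1$ otherwise. If $|\Sigma_x(0)|\le N^{-3}$, then $\hat U_x(E)=E+\mathcal O(1)$ by \eqref{eq:res}, so that $\varrho(\hat U_x(E))\le C2^{-N}M_I$. In all cases $\varrho\lesssim p$. Therefore \eqref{eq:average}, \eqref{eq:K} and \eqref{eq:sigma0} imply
\begin{equation}\label{eq:final}
\EE\sum_{E_j\in I}\sum_{x\in\cL}|\psi_j(x)|^2F_x(E_j)=o(M_I).
\end{equation}

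Suppose now that $x\in\cL$ and $F_x(E_j)=0$. Then $\phi=V\psi_j$ equals $\phi(x)(\delta_x-R^x(0)h_x)$, and $v_x=\Sigma_x(0)$. Hence
\[
K_xV(x)^2|\psi_j(x)|^2=\|\phi\|^2,\qquad1\le|V(x)|=|G_{xx}-v_x|^{-1}\le CN .
\]
By \eqref{eq:BS}, $|\psi_j(x)|^2$ equals $1/K_x$ up to a polynomial factor. It therefore lies in $[e^{-N(\fd+\delta)},e^{-N(\fd-\delta)}]$. By Lemma~\ref{lem:count}, with probability tending to one, $\mathcal N(I)\ge M_I/2$ and the sites outside $\cL$ carry mass $o(1)$ in each $\psi_j$. Together with \eqref{eq:final}, this proves the theorem. \qed

\section{Paramagnetic states}

\begin{proof}[Proof of Theorem~\ref{thm:para}]
The vector $\varphi_x(z)$ of Proposition~\ref{prop:upper} is analytic in the disc $|z-e_n|\le b$. Integrating $G\delta_x=\varphi_x-G\xi_x$ around this disc, and using \eqref{eq:xi} and \eqref{eq:astar}, gives
\begin{equation}\label{eq:Pi}
\|\Pi_n\delta_x\|^2\lesssim e^{-2Na(\rho_*)}=2^{-N}e^{Ns}
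\end{equation}
for all bands in Lemma~\ref{lem:bands}.

1.~If $\eps>\beta_c$, then $\cL=\emptyset$ and $H=H_0$ outside an exponentially unlikely event. By Lemma~\ref{lem:bands}, the spectral projection in question is dominated by a sum of at most $N+1$ of the $\Pi_n$. Now use \eqref{eq:Pi}. For $b<1/(2\Gamma)$ the ground-state energy is at most $e_0+b<-\Gamma N$. So the ground state is covered by the case $\eps=\Gamma$, where $s=0$.

2.~Enlarge $I$ to a window $I'$ with endpoints in $\mathcal G_b$. Let $\chi$ be a Lipschitz function which equals $1$ on $I'$ and vanishes at distance $b/2$ from $I'$. By Lemma~\ref{lem:bands}, $\chi(H_0)=\Pi:=\sum_{e_n\in I'}\Pi_n$. Therefore
\[
\sum_{E_j\in I}\|\psi_j-\Pi\psi_j\|^2\le\|\chi(H)-\chi(H_0)\|_{\rm HS}^2\le C\|V\|_{\rm HS}^2 ,
\]
and the right side has expectation $\lesssim M$. For small $b$, the window $I$ contains a whole interval $[e_n-b,e_n+b]$. Lemma~\ref{lem:count} then gives $\mathcal N(I)\gtrsim e^{Ns}$, which is exponentially larger than $M$. So $\|\psi_j-\Pi\psi_j\|\le e^{-cN}$ for all but an exponentially small fraction of these eigenvectors. Finally, $\|\Pi\psi_j\|_\infty\le e^{-cN}$ by \eqref{eq:Pi}, since $s<\ln2$.

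3.~The bands near $I$ now satisfy $\binom Nn=o(M_I)$. By Lemma~\ref{lem:count}, with probability tending to one, $\mathcal N(I)\ge cM_I$, and at most $CbM_I$ eigenvalues in $I$ lie within $2b$ of some $e_n$. Here $c$ and $C$ do not depend on the small parameter $b$. The rest of $I$ is covered by boundedly many gap windows contained in $I$. Apply Theorem~\ref{thm:loc} or Theorem~\ref{thm:deloc} to them, and let $b\downarrow0$.

For $\Gamma\le1$ the hypothesis holds for every $\eps\in(0,\beta_c)$. Indeed, $s=0$ if $\eps\ge\Gamma$, and $\ln2-s>\lambda^2/2\ge\eps^2/2$ if $\eps<\Gamma$.
\end{proof}

\end{document}
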